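\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\edges}{\mathcal{E}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]

\begin{document}
\title{The arithmetic Kakeya conjecture with square-root many projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a torsion-free abelian group, and let $G\subset V\times V$ consist of $M$ pairs $(x,d)$ with distinct second coordinates. The arithmetic Kakeya conjecture predicts that one of the first few projections $x+td$, $t=1,2,\ldots$, takes nearly $M$ values. We prove that $\sqrt M$ projections suffice. This is the arithmetic counterpart of the three-dimensional Kakeya problem. There is no restriction on the rank of $V$ or on the size of the elements of $G$, and the result also holds over fields whose characteristic exceeds a fixed power of $M$. The proof shows that a hypothetical counter-example contains a dense piece that can be realized by small integers. It then applies degree reduction to this piece, with the primes serving as a third dimension.
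\end{abstract}

\section{Introduction}
Let $V$ be an abelian group. For $t\in\ZZ$, define $\pi_t\colon V\times V\to V$ by $\pi_t(x,d)=x+td$. We regard $(x,d)$ as the line $t\mapsto x+td$, and we call $d$ its \emph{slope} and $t$ a \emph{time}. If $G\subset V\times V$ is a set of lines, then $\pi_t(G)$ is the slice of their union at time $t$. The following conjecture is due to Katz and Tao \cite{KT02}. Several equivalent forms are given by Green and Ruzsa \cite{GR}.

\begin{conj}[Arithmetic Kakeya]\label{AKConj}
For every $\eps>0$ there is an integer $k$ with the following property. If $V$ is torsion-free and $G\subset V\times V$ is a set of $M$ lines with distinct slopes, then $\#\pi_t(G)\geq M^{1-\eps}$ for some $1\leq t\leq k$.
\end{conj}

This problem grew out of the arithmetic approach to the Euclidean Kakeya conjecture \cite{Bou99,KT99}, which it implies. Bourgain \cite{Bou91} had earlier been led to a weaker form, in which $k$ may be any fixed power of $M$, by Montgomery's conjectures on Dirichlet polynomials. The Euclidean problem has since been settled by other means. Wang and Zahl proved the sticky case in $\RR^3$ \cite{WZ22} and then the general case in $\RR^3$ \cite{WZ25}. The conjecture in all dimensions follows from OpenAI's recent proof of local smoothing; see \cite{XW}. Both forms of the arithmetic conjecture remain open; see \cite{BCKKW} for a recent discussion.

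For bounded $k$, Katz and Tao \cite{KT02} obtained a slice of size about $M^{0.5969}$. When $k$ grows, it is natural to write $M=k^{n-1}$, since this is the number of lines in a Kakeya set in the grid $[k]^n$. In the arithmetic problem $n$ is only a parameter, and there is no ambient $n$-dimensional geometry to work with. The Szemer\'edi--Trotter theorem produces a slice of size $\gtrsim\min(M,\sqrt{kM})$. This matches Wolff's exponent $(n+2)/2$, and it gives the conjectured bound when $n\leq2$. For a related estimate on unions of integer progressions, see Chen and Korsky \cite{CK}. Our main result gives the conjectured bound when $n\leq 3$.

\begin{thm}\label{mainThm}
For every $\eps>0$ there is a constant $C$ with the following property. Let $H\geq C$, and let $T\subset\ZZ\cap[-H,H]$ have $k\geq2$ elements. Let $V$ be a vector space over $\QQ$, or over $\FF_p$ with $p\geq H^C$. If $G\subset V\times V$ is a set of $M\leq k^2$ lines with distinct slopes, then
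\[
\frac1k\sum_{t\in T}\#\pi_t(G)\geq H^{-\eps}M.
\]
\end{thm}

The main case is $T=\{1,\ldots,k\}$ with $k=H=\lceil\sqrt M\rceil$. Every torsion-free abelian group embeds in a vector space over $\QQ$, so the theorem applies to all the sets $G$ in Conjecture \ref{AKConj}, for instance to arbitrary real or complex lines. The parameter $H$ controls the times only. A partitioning argument gives a bound for larger sets.

\begin{cor}\label{mainCor}
Let $\eps$, $H$ and $T$ be as in Theorem \ref{mainThm}, and let $V$ be torsion-free. Every set $G\subset V\times V$ of $M$ lines with distinct slopes satisfies
\[
\frac1k\sum_{t\in T}\#\pi_t(G)\gtrsim H^{-\eps}\min\big(M,\ k\sqrt M\big).
\]
\end{cor}

\subsection{A sketch of the proof}
Suppose that Theorem \ref{mainThm} fails, and join two lines if they meet at a time in $T$. The resulting graph has degree about $H^\eps k$. This exceeds both $\sqrt M$ and $k$, and we use both inequalities.

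\medskip
\noindent{\bf Step 1: Rectification}\\
Since the degree exceeds $\sqrt M$, the graph has many four-cycles. Each one gives linear relations among slopes, with small coefficients. In Section \ref{rectSec} we use four-cycles to run a random walk on the neighbors of a fixed line. If a few randomly chosen neighbors satisfied no relation with small coefficients, then the walk would have more than $M$ possible endpoints. It follows that boundedly many slopes generate a large part of the configuration. We can then replace this part by a configuration in $\ZZ^2$ whose coordinates have size $H^{O(1)}$. This is a rectification principle in the spirit of \cite{BLR}. The passage from many local relations to bounded dimension is familiar from Sylvester--Gallai theory \cite{BDWY}.

\medskip
\noindent{\bf Step 2: Curves inside residue classes}\\
If two integer lines $(x,d)$ and $(x',d')$ meet at an integer time, then they are congruent, as points of $\ZZ^2$, modulo $|d-d'|$. Distinct slopes therefore give many congruences to different moduli. Take an integer polynomial with small coefficients that vanishes on a random sample of our points. At any further point its value is divisible by many of these moduli, and we would like to conclude that the value is zero. This is an arithmetic form of the degree reduction of Guth and Katz \cite{GK10,GK15}. The combination of auxiliary polynomials with congruences comes from the determinant method \cite{BP,HB} and from work on the inverse sieve problem \cite{HV,Wal}. Siegel's lemma, congruences and bounds for integer points on curves are also combined in the recent work \cite{FG} on detecting collinear points.

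The argument fails when the moduli are built from a small supply of primes. In that case we pass to a residue class, which is the analogue of passing to a fat tube in \cite{WZ22}. In Section \ref{localSec} we reveal the prime factors of a modulus one at a time while tracking a potential, somewhat as in the quality increment of Koukoulopoulos and Maynard \cite{KM}. This locates residue classes in which degree reduction works, and produces curves of bounded degree inside them.

\medskip
\noindent{\bf Step 3: Merging the curves}\\
The curves from Step 2 might contain few points. However, a curve occupies few residue classes modulo every prime. In Section \ref{mergeSec} we use this to manufacture new congruences, to which Step 2 can be applied again. After boundedly many rounds, the curves are so large that they account for a constant proportion of the graph. But a curve of bounded degree supplies only $O(k)$ neighbors to each of its points. This is a contradiction.

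\subsection{Theorem \ref{mainThm} versus the arithmetic Kakeya conjecture}
We do not prove Conjecture \ref{AKConj}, nor its weaker form with $k=M^\theta$ for any $\theta<1/2$. Steps 1 and 2 both require the degree to exceed $\sqrt M$. Our collisions are also exact, so Theorem \ref{mainThm} does not give a new proof of the Kakeya conjecture in $\RR^3$. For the same reason it says nothing about a full set of $p$ slopes in $\FF_p$.

Some control on the size of the times is necessary. Let $G=[km]\times[m]$ with $m=\lfloor\sqrt k\rfloor$, so that $M\sim k^2$ and $\#\pi_j(G)\lesssim M^{3/4}$ for $1\leq j\leq k$. Fix an integer $c>km$, put $L=\prod_{j\leq k}(c-j)$, and apply the map $(x,d)\mapsto(Ld,\ x+cd)$. The image has distinct slopes, and its slices at the $k$ integer times $L/(j-c)$ have size $O(M^{3/4})$. Thus no projectively invariant incidence theorem can prove Theorem \ref{mainThm}.

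\section{Collision graphs and congruence graphs}
Here we state the two results on which Theorem \ref{mainThm} rests, and we deduce the theorem and its corollary from them. The set $T\subset\ZZ\cap[-H,H]$ has $k$ elements throughout, and $0<\eps<1$.

\begin{defn}
An \emph{$r$-collision graph} in $V$ is a graph on a nonempty finite set $S\subset V\times V$ of lines with distinct slopes, with two properties. First, each edge $PQ$ has a time $t=t(PQ)\in T$ for which $\pi_t(P)=\pi_t(Q)$. Second, each vertex meets at most $r$ edges of any given time.
\end{defn}

\begin{prop}\label{rectProp}
For every $\eps>0$ there is a constant $C$ with the following property. Let $H\geq C$ and $r\geq H^\eps/4$, and let $V$ be a vector space over $\QQ$, or over $\FF_p$ with $p\geq H^C$. Suppose there is an $r$-collision graph in $V$ with at most $k^2$ vertices and minimum degree at least $kr/8$. Then there is an $r$-collision graph in $\ZZ$ with at most $k^2$ vertices, all in $[-H^C,H^C]^2$, and with average degree at least $H^{-\eps/2}kr$.
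\end{prop}

By a \emph{curve} we mean the zero set of an irreducible polynomial in two variables over $\QQ$.

\begin{thm}\label{congThm}
For every $\eps>0$ there are $e$ and $H_0$ with the following property. Let $H\geq H_0$, and let $\edges$ be the edge set of a graph on $S\subset\ZZ^2\cap[-H,H]^2$. Suppose that each edge $PQ$ is labeled by a positive integer $\lambda$ with $P\equiv Q\pmod\lambda$, and that no vertex meets more than two edges with the same label. Suppose also that each $P\in S$ has at most $\kappa$ neighbors on any curve of degree at most $e$ through $P$. Then
\[
\#\edges\leq H^\eps(\#S)^{3/2}+8\kappa\,\#S.
\]
\end{thm}

Proposition \ref{rectProp} is proved in Section \ref{rectSec}. The proof of Theorem \ref{congThm} occupies Sections \ref{toolsSec}--\ref{mergeSec}.

\begin{proof}[Proof of Theorem \ref{mainThm}]
Suppose that the conclusion fails, and let $r=\lfloor H^\eps/2\rfloor$. For each $t\in T$, divide every fiber of $\pi_t|_G$ into groups of size $r$, leaving fewer than $r$ lines over. The number of pairs $(P,t)$ that are left over is at most $rH^{-\eps}kM\leq kM/2$. Join any two lines in the same group. Two lines with distinct slopes meet at no more than one time, so we obtain an $r$-collision graph with at least $kM(r-1)/4\geq kMr/8$ edges. It has a subgraph of minimum degree at least $kr/8$. In particular $kr/8\leq k^2$, so $r\leq8k$.

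Proposition \ref{rectProp} gives an $r$-collision graph on a set $S\subset\ZZ^2\cap[-H^C,H^C]^2$, with $\#S\leq k^2$ and average degree at least $H^{\eps/2}k/4$. Label the edge joining $(x,d)$ to $(x',d')$ by $|d-d'|$. This number divides $x-x'=-t(d-d')$. Each label occurs at most twice at each vertex, because the slopes are distinct.

The neighbors of $P$ at time $t$ lie on the line through $P$ with direction $(-t,1)$. A curve of degree at most $e$ either is one of these $k$ lines, or meets each of them in at most $e$ points. Hence we may take $\kappa=(e+8)k$. We apply Theorem \ref{congThm} with $H^C$ in place of $H$ and $\eps/(4C)$ in place of $\eps$. It bounds the average degree by $2H^{\eps/4}k+16(e+8)k$, which is a contradiction for large $H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainCor}]
We may assume that $M>k^2$. We may also assume that $V=\RR$, since the coordinates of $G$ generate a group that embeds in $\RR$. Let $s=\lfloor k^2/2\rfloor\geq2$. By the simplicial partition theorem \cite{Mat}, we can divide $G\subset\RR^2$ into sets $G_i$ with $s\leq\#G_i<2s$, each contained in a possibly degenerate simplex, so that every line crosses $O(\sqrt{M/s})$ of the simplices. Here a line \emph{crosses} a simplex if it meets the simplex without containing it.

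For each $i$, at most one time $t$ has a fiber that contains the $i$-th simplex, and for that time $\#\pi_t(G_i)=1$. Such pairs $(i,t)$ account for at most half of $\sum_{i,t}\#\pi_t(G_i)$. Theorem \ref{mainThm}, applied to each $G_i$, now gives
\[
H^{-\eps}kM\leq\sum_{t\in T}\sum_i\#\pi_t(G_i)\lesssim\frac{\sqrt M}{k}\sum_{t\in T}\#\pi_t(G).\qedhere
\]
\end{proof}

\section{Rectification}\label{rectSec}
This section is devoted to Proposition \ref{rectProp}. Fix a graph as in that proposition, with vertex set $S$, and put $R=kr/8$. We have
\begin{equation}\label{basicSizes}
\#S\leq k^2\leq 9H^2,\qquad \#S/R^2\leq64r^{-2},\qquad k\geq r/8.
\end{equation}
Implicit constants may depend on $\eps$. Every rational number that we use will have numerator and denominator $H^{O(1)}$, and so it acts on $V$ if the characteristic is zero or a large enough power of $H$.

We say that $c\in\QQ^j$ has \emph{height} at most $h$ if $c=(n_1,\ldots,n_j)/n_0$ for integers $|n_i|\leq h$. We write $\operatorname{span}_h(v_1,\ldots,v_j)$ for the set of vectors $\sum c_iv_i$ with $c$ of height at most $h$. The vectors $v_1,\ldots,v_j$ are \emph{$h$-independent} if they satisfy no nontrivial relation $\sum n_iv_i=0$ with integers $|n_i|\leq h$.

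For an edge $PQ$, let $\Delta(PQ)$ be the slope of $Q$ minus the slope of $P$. Then
\begin{equation}\label{edgeIdentity}
\pi_t(Q-P)=\big(t-t(PQ)\big)\Delta(PQ)\quad\text{for every }t\in\ZZ.
\end{equation}

\subsection{A random walk on the neighbors of a line}

\begin{lem}\label{seedLem}
There are a vertex $O$, an integer $j=O(1)$, vectors $v_1,\ldots,v_j\in V$ and a number $h=H^{O(1)}$ such that $\Delta(OX)\in\operatorname{span}_h(v_1,\ldots,v_j)$ for $\gtrsim R$ neighbors $X$ of $O$.
\end{lem}

\begin{proof}
{\bf Step 1: One step of the walk.}
Let $E=\sum_P\deg P$. Choose $O$ with probability $\deg O/E$, and let $A$ and $X$ be independent uniform neighbors of $O$. Let $Q$ be a conditionally independent copy of $O$ given $(A,X)$. Finally, let $X'$ be a conditionally independent copy of $X$ given $(A,O,Q)$. Thus $(A,O,Q,X)$ and $(A,O,Q,X')$ have the same distribution. Writing $Z$ for the sum of $1/\deg Y$ over the common neighbors $Y$ of $A$ and $X$, we have
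\[
\PP(X\mid A)=\frac Z{\deg A},\qquad \PP(Q\mid A,O,X)=\frac1{Z\deg Q},\qquad \PP(A,O,Q,X)=\frac1{EZ\deg O\deg Q}.
\]

Let $\eta=r^{-1/4}$. Outside an event of probability at most $\eta$ we have $\PP(X\mid A)\geq\eta/\#S$. Outside another such event we have $\PP(A,O,Q)\geq\eta/(E\deg A)$, because the numbers $1/(E\deg A)$ sum to $1$ over all triples in which $O$ and $Q$ are neighbors of $A$. When both inequalities hold, \eqref{basicSizes} gives
\begin{equation}\label{spreadBounds}
\PP(Q\mid A,O,X)\leq\frac{\#S}{\eta R^2}\leq64r^{-7/4},\qquad
\PP(X\mid A,O,Q)\leq\frac{\#S}{\eta^2R^2}\leq64r^{-3/2}.
\end{equation}

Let $t_1,\ldots,t_6$ be the times of the edges $OA$, $AQ$, $OX$, $XQ$, $OX'$, $X'Q$, in this order. We call the step \emph{good} if
\[
t_1\neq t_2,\quad t_3\neq t_4,\quad t_5\neq t_6,\quad t_2\neq t_4,\quad t_2\neq t_6,\quad\text{and}\quad \PP(X'\mid A,O,Q)\leq64r^{-3/2}.
\]
We claim that this has probability $1-O(\eta)$. Given $(A,O,X)$, at most $r$ choices of $Q$ have $t_2=t_1$. So the first bound in \eqref{spreadBounds} handles the first condition, and the next two follow by symmetry. Since $(A,Q,X)$ is distributed like $(A,O,X)$, we have $\PP(t_2=t_4)\leq r/R=O(1/r)$, and likewise for $t_6$. The last condition is the second bound in \eqref{spreadBounds}.

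Put $\alpha=\Delta(OA)$, $\xi=\Delta(OX)$ and $\xi'=\Delta(OX')$. By \eqref{edgeIdentity}, the affine function $t\mapsto\pi_t(Q-O)$ takes the values $(t_2-t_1)\alpha$, $(t_4-t_3)\xi$ and $(t_6-t_5)\xi'$ at the times $t_2$, $t_4$ and $t_6$. Hence in a good step
\begin{equation}\label{stepRelation}
\xi'=u\xi+v\alpha,\qquad u=\frac{(t_6-t_2)(t_4-t_3)}{(t_4-t_2)(t_6-t_5)}\neq0,\qquad
\frac vu=\frac{t_2-t_1}{t_4-t_3}\cdot\frac{t_4-t_6}{t_6-t_2}.
\end{equation}
Given $(A,O,Q,X)$, the rational number $v/u$ determines $t_6$. It therefore determines $X'$ up to $r$ choices.

\medskip
\noindent{\bf Step 2: Iteration.}
Let $j=\lceil6/\eps\rceil$. Choose $O$ as before, and let $X_0,A_1,\ldots,A_j$ be independent uniform neighbors of $O$. For $i=1,\ldots,j$, generate $(Q_i,X_i)$ from $(A_i,O,X_{i-1})$ in the way that $(Q,X')$ was generated from $(A,O,X)$. By induction, $X_{i-1}$ is a uniform neighbor of $O$, and it is independent of $A_i$ given $O$. So each step has the distribution from Step 1, and with probability at least $3/4$ all $j$ steps are good.

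Write $\alpha_i=\Delta(OA_i)$ and $\xi_i=\Delta(OX_i)$, and let $u_i,v_i$ be the coefficients from \eqref{stepRelation}. If all steps are good, then
\[
\xi_j=c_0\xi_0+c_1\alpha_1+\cdots+c_j\alpha_j,\qquad c_0=u_1\cdots u_j,\qquad\frac{c_i}{c_0}=\frac{v_i}{u_i}\cdot\frac1{u_1\cdots u_{i-1}}.
\]
The vector $c$ has height at most $h_0$, for some fixed $h_0=H^{O(1)}$. Let $h=2h_0^2$.

Condition on values of $O,X_0,A_1,\ldots,A_j$ for which $\xi_0,\alpha_1,\ldots,\alpha_j$ are $h$-independent, and fix $Y\in S$. By independence, all good walks that end at $Y$ have the same vector $c$. For such a walk, $v_i/u_i$ is determined by the first $i-1$ steps. Once $Q_i$ has been drawn, this leaves at most $r$ choices for $X_i$, each of conditional probability at most $64r^{-3/2}$. So the probability that all steps are good and $X_j=Y$ is at most $(64r^{-1/2})^j$. Summing over $Y$, the conditional probability that all steps are good is at most $9H^2(64r^{-1/2})^j\leq1/4$.

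It follows that $\xi_0,\alpha_1,\ldots,\alpha_j$ fail to be $h$-independent with probability at least $1/2$. Given $O$, these vectors are independent and identically distributed. Therefore
\[
\PP\big(\xi_0\in\operatorname{span}_h(\alpha_1,\ldots,\alpha_j)\big)\geq\frac1{2(j+1)}.
\]
It remains to fix values of $O,A_1,\ldots,A_j$ for which the conditional probability is at least this large.
\end{proof}

\subsection{A rational model}
Set $\delta=\eps/40$.

\begin{lem}\label{rationalLem}
There is an $r$-collision graph in $\QQ$ with at most $k^2$ vertices, all of height $H^{O(1)}$, and with average degree $\gtrsim H^{-\delta}kr$.
\end{lem}

\begin{proof}
Translating $S$ preserves all collisions, so we may assume that the vertex $O$ from Lemma \ref{seedLem} is $(0,0)$. Let $B_0$ be the set of neighbors supplied by that lemma. Form $B_{i+1}$ by adding to $B_i$ every vertex that has more than $r$ neighbors in $B_i$. Such a vertex meets lines of $B_i$ at two different times, and it can be recovered from these two values by interpolation. Thus for $i=O(1)$, both coordinates of each element of $B_i$ lie in $\operatorname{span}_{h}(v_1,\ldots,v_j)$ for some $h=H^{O(1)}$.

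The degrees in $B_i$ sum to at least $R\,\#B_i\gtrsim k^2r^2$. At most $r\,\#S\leq rk^2$ edges go from $B_i$ to the complement of $B_{i+1}$. So $B_{i+1}$ spans $\gtrsim R\,\#B_i$ edges. For some $i\leq3/\delta$ we have $\#B_{i+1}\leq H^\delta\#B_i$. The graph induced on $B=B_{i+1}$ then has average degree $\gtrsim H^{-\delta}kr$.

We may assume that $h\geq H$. If $v_1,\ldots,v_j$ are not $h^6$-independent, we use a relation to eliminate one of them, at the cost of replacing $h$ by $h^{O(1)}$. After at most $j$ repetitions, the remaining vectors are $h^6$-independent for the current value of $h$.

Now replace each coordinate of each element of $B$ by its coefficient vector. For an edge of time $t$, the identity $(x-x')+t(d-d')=0$ becomes, after clearing denominators, a relation among the $v_i$ with coefficients at most $h^6$. This relation must be trivial. So the identity also holds for the coefficient vectors. Finally, apply the linear map $c\mapsto\sum_ic_iK^i$, where $K$ is an integer between $10h^2$ and $11h^2$. It is injective on vectors of height at most $h$, so the slopes remain distinct.
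\end{proof}

\subsection{Proof of Proposition \ref{rectProp}}
The denominators in Lemma \ref{rationalLem} are individually small, but their least common multiple could be enormous. We use the integrality of the times to find a dense subgraph with a small common denominator.

\begin{proof}[Proof of Proposition \ref{rectProp}]
Take the graph from Lemma \ref{rationalLem}, with vertex set $B\subset\QQ^2$. For an edge $PQ$ of time $t$, let $b(PQ)$ be the denominator of $\pi_t(P)=\pi_t(Q)$. For $P\in B$, let $T(P,b)$ be the set of $t\in T$ for which $\pi_t(P)$ has denominator $b$. By the divisor bound, this set is nonempty for only $H^{o(1)}$ values of $b$.

Delete each edge $PQ$ for which $T(P,b(PQ))$ or $T(Q,b(PQ))$ has fewer than $H^{-2\delta}k$ elements. This removes at most $H^{-2\delta+o(1)}kr\,\#B$ edges, which is less than half of them.

Let $PQ$ be a remaining edge, with $P=(x,d)$ and $b=b(PQ)$. Let $g$ be the denominator of $bd$. Since $bx+tbd\in\ZZ$ for $t\in T(P,b)$, we have $gbP\in\ZZ^2$, and the elements of $T(P,b)$ are all congruent modulo $g$. Thus $g$ divides $t-t'$ for $\gtrsim H^{-4\delta}k^2$ pairs of distinct times. Each difference $t-t'$ has $H^{o(1)}$ divisors, so only $H^{4\delta+o(1)}$ values of $g$ can occur in the whole graph.

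By pigeonholing, we keep an $H^{-8\delta-o(1)}$ proportion of the edges and arrange that the values $g,g'$ at the two endpoints are the same for every edge. Next we sort the edges by $b$. Each vertex appears in $H^{o(1)}$ of the resulting subgraphs, so one of them has average degree at least $H^{-10\delta}kr$. Multiplying its vertices by $gg'b$ gives the required graph.
\end{proof}

\section{Auxiliary polynomials}\label{toolsSec}
We now begin the proof of Theorem \ref{congThm}. From here on all points lie in $\ZZ^2\cap[-H,H]^2$. Constants may depend on a parameter $\gamma\in(0,1)$, and $H$ is large in terms of $\gamma$. Put
\[
\Lambda=\exp(\log H/\log\log H),
\]
and write $A\lessapprox B$ if $A\leq\Lambda^{O(1)}B$. By the divisor bound, a nonzero integer of size $H^{O(1)}$ has $\lessapprox1$ divisors. One of size at most $2H$ has at most $\Lambda$ positive divisors.

\begin{defn}
A \emph{congruence graph} is a finite multigraph without loops whose vertices are points, with two properties. First, each edge $PQ$ has a positive integer label $\lambda$ with $P\equiv Q\pmod\lambda$. Second, each vertex meets $\lessapprox1$ edges with any given label.
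\end{defn}

All labels are at most $2H$, and any two vertices are joined by $\lessapprox1$ edges.

\begin{lem}\label{foreignLem}
Let $C$ be a curve of degree $O(1)$, and let $Q\notin C$ be a vertex of a congruence graph. Then $\lessapprox1$ edges join $Q$ to points of $C$.
\end{lem}

\begin{proof}
Let $e=\deg C$. We may assume that $C$ contains $e^2+1$ vertices. By Cramer's rule, some nonzero integer polynomial $F$ of degree at most $e$, with coefficients $H^{O(1)}$, vanishes at these vertices. By B\'ezout's theorem, $F$ defines $C$. The label of an edge from $Q$ to $C$ divides $F(Q)$, which is a nonzero integer of size $H^{O(1)}$.
\end{proof}

We need the Bombieri--Pila bound with its optimal dependence on the degree, which is due to Binyamini, Cluckers and Novikov.

\begin{thm}[\cite{BCN}]\label{BCNThm}
A curve of degree $d$ contains at most $C_0d^2H^{2/d}(\log H)^{C_0}$ points of $\ZZ^2\cap[-H,H]^2$, where $C_0$ is an absolute constant.
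\end{thm}

For a curve that is not geometrically irreducible, this already follows from B\'ezout's theorem. Let $F$ be a nonzero rational polynomial of degree $D$. We call a point \emph{$e$-exceptional} for $F$ if it lies on a component of $\{F=0\}$ of degree greater than $e$, or on two different components. Theorem \ref{BCNThm} and B\'ezout's theorem give
\begin{equation}\label{exceptionalCount}
\#\{\text{$e$-exceptional points}\}\lessapprox D^2H^{2/e}.
\end{equation}

The next lemma is the degree reduction step. It is close to arguments of Walsh \cite{Wal}. Let $\nu$ be a probability measure on $\ZZ^2\cap[-H,H]^2$, and for a prime $p$ put $\rho_p(P)=\nu\{Q:Q\equiv P\pmod p\}$.

\begin{defn}\label{pinnedDefn}
Let $D\geq1$ be an integer. A point $P$ is \emph{$D$-pinned} if one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item At least $30D\log H$ primes $p$ satisfy $\rho_p(P)\geq D^{-2}$.
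\item There is a finite set of primes $p$, each with $\rho_p(P)<D^{-2}$, such that the union of the residue classes of $P$ modulo these primes has measure at least $100D^{-1}\log H$.
\end{enumerate}
\end{defn}

\begin{lem}\label{pinnedLem}
Some nonzero integer polynomial of degree $O(D\log H)$ vanishes at every $D$-pinned point.
\end{lem}

\begin{proof}
Let $P$ be $D$-pinned. We claim that there are at least $30D\log H$ disjoint sets of primes, for each of which the union of the corresponding classes of $P$ has measure at least $D^{-2}$. In case (a) we use singletons. In case (b) we add the primes one at a time, and we begin a new set whenever the current set has added measure at least $D^{-2}$ to the running union. Each set adds less than $2D^{-2}$, and the claim follows.

Draw $D^2$ independent samples from $\nu$. There are $N=(2D+1)(D+1)\geq2D^2$ monomials of degree at most $2D$. By Siegel's lemma, the samples are zeros of a nonzero integer polynomial $F$ of degree at most $2D$ with coefficients at most $NH^{2D}$. In particular $|F(P)|\leq N^2H^{4D}\leq H^{5D}$.

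If a sample is congruent to $P$ modulo $p$, then $p$ divides $F(P)$. So each of our sets contains a prime factor of $F(P)$, except with probability at most $\exp(-1)$. By Markov's inequality, with probability at least $1/4$ this happens for at least half of the sets. Since $2^{15D\log H}>H^{5D}$, we then have $F(P)=0$. There are at most $9H^2$ points, so with positive probability the product of $O(\log H)$ independent copies of $F$ vanishes at all the $D$-pinned points.
\end{proof}

\section{Curves inside residue classes}\label{localSec}
In this section we cover a substantial part of a dense congruence graph by curves, each of which lives in a single residue class.

\begin{defn}
A \emph{block} is a triple $(K,a,C)$, where $C$ is a curve, $a$ is a positive integer called the \emph{modulus}, and $K\subset C$ is a set of points that are all congruent modulo $a$. A family of blocks is \emph{separated} if no point belongs to two blocks with the same modulus. The block $(K,a,C)$ \emph{covers} an edge if both endpoints lie in $K$ and $a$ divides the label.
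\end{defn}

\begin{prop}\label{localProp}
Let $\edges$ be the edge set of a congruence graph on $S$, and suppose that $\#\edges\geq H^\gamma(\#S)^{3/2}$. Then there is a separated family of blocks in $S$, with curves of degree at most $e=\lceil40/\gamma\rceil$, that covers at least $(\log H)^{-15}\#\edges$ edges and satisfies
\begin{equation}\label{fewIncidences}
\sum\#K\lessapprox H^{-\gamma/4}\#\edges.
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1: Normalization.}
Replace each label by the product of its distinct prime factors larger than $\sqrt{\log H}$. The new label $a$ has $\omega(a)\leq3\log H/\log\log H$ prime factors. With $s=1/\log\log H$, the number of old labels that give rise to $a$ is at most
\[
(2H)^s\prod_{p\mid a}(p^s-1)^{-1}\prod_{p\leq\sqrt{\log H}}(1-p^{-s})^{-1}\ \leq\ (2H)^s\,2^{\omega(a)}\,(3/s)^{\sqrt{\log H}}\ \lessapprox\ 1.
\]
So we still have a congruence graph. By pigeonholing, we may assume that all labels have the same number $\omega$ of prime factors. We then repeatedly delete vertices of small degree. This leaves at least $(\log H)^{-1}\#\edges$ edges, and every remaining vertex has degree $\gtrapprox\#\edges/\#S$.

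For squarefree $a$, let $R_a(P)$ be the number of edges at $P$ whose label is divisible by $a$. Let $E_a(P)$ be the sum of $R_a(Q)$ over all $Q\equiv P\pmod a$. When $R_a(P)>0$, define
\[
\Phi_a(P)=a^\eta\,R_a(P)^{3/2}E_a(P)^{-1/2},\qquad\eta=\gamma/10.
\]
We say that $P$ is \emph{rich} for $a$ if $\Phi_a(P)\geq H^{\gamma/2}$. Since $a\leq2H$ and $E_a\geq R_a$, a rich point satisfies
\begin{equation}\label{richBounds}
R_a(P)^3\geq H^{\gamma/2}E_a(P)\quad\text{and}\quad R_a(P)\geq H^{\gamma/4}.
\end{equation}
Every vertex has $\Phi_1(P)\gtrapprox H^\gamma$. On the other hand, if $a$ has $\omega$ prime factors then $R_a(P)\lessapprox1$, so no point is rich for $a$.

\medskip
\noindent{\bf Step 2: Revealing the primes.}
Choose a uniformly random directed edge $PQ$, and a uniformly random ordering of the prime factors of its label. Let $a_i$ be the product of the first $i$ primes. Let $\chi_i$ be the indicator of the event that both $P$ and $Q$ are rich for $a_i$.

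The quantity $\min(\Phi_{a_i}(P),\Phi_{a_i}(Q))$ is $\gtrapprox H^\gamma$ at $i=0$, and it is less than $H^{\gamma/2}$ at $i=\omega$. A decrease in its logarithm is at most the sum of the decreases at $P$ and at $Q$. Since $P$ and $Q$ play symmetric roles,
\begin{equation}\label{totalDrop}
\sum_{i<\omega}\EE\Big[\chi_i\log_+\frac{\Phi_{a_i}(P)}{\Phi_{a_{i+1}}(P)}\Big]\geq\frac\gamma5\log H.
\end{equation}

On each residue class modulo $a$, define the probability measure $\nu=R_a/E_a$. For $p\nmid a$, let $\rho_p=\rho_p(P)$ be defined using this measure, and put $\sigma_p=R_{ap}(P)/R_a(P)$. When $\sigma_p>0$ we have
\[
\frac{\Phi_a(P)}{\Phi_{ap}(P)}=X_pY_p^{1/2},\qquad X_p=\frac{p^{-\eta}\rho_p^{1/2}}{\sigma_p},\qquad Y_p=\frac{E_{ap}(P)}{E_a(P)\,\sigma_p\,\rho_p}.
\]
Condition on $a_i=a$, on $a_{i+1}=ap$, and on the class of $P$ modulo $ap$. Then $P$ has distribution $R_{ap}/E_{ap}$, because all labels have $\omega$ prime factors. So the conditional mean of $Y_p$ is at most $\sum_PR_a(P)/(E_a\rho_p)=1$, where the sum is over that class. Hence the factors $Y_p$ contribute at most $\omega=o(\log H)$ to \eqref{totalDrop}.

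Let $\sigma_p^*\leq\sigma_p$ be defined like $\sigma_p$, but counting in the numerator only those edges whose endpoints are both rich for $a$. Put
\[
W(P,a)=\sum_{p\nmid a}\sigma_p^*\log_+X_p.
\]
Given $P$ and $a_i=a$, the edge is uniform among the $R_a(P)$ possibilities, and the next prime is uniform among its $\omega-i$ remaining factors. Therefore
\[
\sum_{i<\omega}\frac{\EE\,W(P,a_i)}{\omega-i}\geq\frac\gamma6\log H.
\]
Fix an index $i$ with $\EE\,W(P,a_i)\geq2W_0$, where $W_0=c\log H/\log\log H$ and $c=c(\gamma)>0$. We call $(P,a)$ \emph{good} if $a$ has $i$ prime factors and $W(P,a)\geq W_0$.

Since $X_p\leq R_a(P)\leq H^{O(1)}$, each edge contributes $O((\log H)^2/R_a(P))$ to $W(P,a)$. In particular $W\lesssim(\log H)^2$, and so $(P,a_i)$ is good with probability at least $(\log H)^{-2}$.

\medskip
\noindent{\bf Step 3: Good points are pinned.}
Fix $a$ with $i$ prime factors, and fix a residue class modulo $a$. In this step and the next we consider only edges in this class whose label is divisible by $a$, and we write $E=E_a$. The \emph{level} of a rich point $P$ is the largest power of two not exceeding $R_a(P)$.

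Let $P$ be a good point of level $R_1$. Call a level \emph{popular} if it receives at least $(\log H)^{-4}R_a(P)$ edges from $P$. The other levels together contribute $o(1)$ to $W(P,a)$, so a popular level exists. Let $R_2$ be the lowest one, and call $(R_1,R_2)$ the \emph{type} of $P$. Edges to rich points of level at least $R_2$ contribute at least $W_0/2$ to $W(P,a)$. Put
\[
D_0=\Big\lceil\frac{H^\delta E}{R_1R_2}\Big\rceil,\qquad\delta=\gamma/20.
\]
The point $P$ has $\gtrapprox R_1$ distinct neighbors of level $R_2$, so $E\gtrapprox R_1R_2$ and the rounding is harmless. We claim that $P$ is $D$-pinned, either for $D=D_0$ or for some power of two $D\leq2D_0$.

Suppose first that the primes with $\rho_p<D_0^{-2}$ account for at least $W_0/4$ of the contribution above. Then $\gtrapprox R_1$ distinct points of level at least $R_2$ are congruent to $P$ modulo one of these primes. These points have total measure $\gtrapprox R_1R_2/E$. So Definition \ref{pinnedDefn}(b) holds with $D=D_0$.

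Otherwise we use $\sigma_p^*\log_+X_p\leq\sigma_pX_p$ to obtain
\[
\sum p^{-\eta}\rho_p^{1/2}\geq W_0/4,
\]
where the sum is over a finite set of primes with $p>\sqrt{\log H}$ and $\rho_p\geq D_0^{-2}$. The primes with $\rho_p\leq p^{-3}$ contribute $O(1)$. The others satisfy $p^{-\eta}\leq(\log H)^{-\eta/4}\rho_p^{\eta/6}$. Hence
\begin{equation}\label{manyPrimes}
\sum\rho_p^{1/2+\eta/6}\gtrsim\frac{(\log H)^{1+\eta/4}}{\log\log H}.
\end{equation}
Sort these primes by the power of two $D\leq2D_0$ for which $D^{-2}\leq\rho_p<4D^{-2}$. If Definition \ref{pinnedDefn}(a) failed for every such $D$, then the left side of \eqref{manyPrimes} would be $\lesssim\sum_DD^{-\eta/3}\log H\lesssim\log H$. This is impossible, and the claim follows.

By Lemma \ref{pinnedLem}, the good points of type $(R_1,R_2)$ are zeros of a nonzero polynomial $F$ with
\begin{equation}\label{degF}
\deg F\lessapprox\frac{H^\delta E}{R_1R_2}.
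\end{equation}

\medskip
\noindent{\bf Step 4: Constructing the blocks.}
Keep only the classes in which the good points have measure at least $\frac12(\log H)^{-2}$. Our random pair $(P,a_i)$ falls in such a class with probability at least $\frac12(\log H)^{-2}$. In each of these classes, choose a type $(R_1,R_2)$ for which at least $(\log H)^{-9}E$ directed edges go from good points of that type to rich points of level $R_2$. Let $F$ be the polynomial for this type.

We discard two kinds of these edges. By \eqref{exceptionalCount}, \eqref{degF} and \eqref{richBounds}, and since $2/e\leq\delta$, the number with an $e$-exceptional endpoint is
\[
\lessapprox H^{3\delta}\frac{E^2\max(R_1,R_2)}{(R_1R_2)^2}\lesssim H^{3\delta-\gamma/2}E.
\]
For each remaining edge $PQ$, the point $P$ lies on exactly one component of $\{F=0\}$, and this component has degree at most $e$. There are at most $E/R_2$ choices of $Q$. By Lemma \ref{foreignLem}, the number of edges for which $Q$ is not on the component of $P$ is
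\[
\lessapprox\frac E{R_2}\deg F\lessapprox H^\delta\frac{E^2}{R_1R_2^2}\lesssim H^{\delta-\gamma/2}E.
\]
Both quantities are negligible compared with $(\log H)^{-9}E$.

For each component $C$ of degree at most $e$, form the block $(K,a,C)$, where $K$ consists of the rich points of the class that lie on $C$ and are not $e$-exceptional. Taken over all $a$ and all classes, these blocks form a separated family. They cover our random edge with probability at least $(\log H)^{-12}$, so they cover at least $(\log H)^{-15}\#\edges$ of the original edges. Finally, $\sum\#K$ is at most the number of pairs $(P,a)$ with $P$ rich for $a$. By \eqref{richBounds}, this number is at most
\[
H^{-\gamma/4}\sum_{P,a}R_a(P)\leq H^{-\gamma/4}\,2^{\omega+1}\#\edges,
\]
which gives \eqref{fewIncidences}.
\end{proof}

\section{Merging the curves}\label{mergeSec}
The blocks from Proposition \ref{localProp} may be much smaller than the degree of the graph. We now remove this defect.

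\subsection{Finding a large curve}

\begin{prop}\label{largeCurveProp}
Suppose that a congruence graph on a nonempty set $S$ has at least $R\,\#S$ edges, where $R\geq H^\gamma(\#S)^{1/2}$. Then some curve of degree at most $e=\lceil120/\gamma\rceil$ contains $\gtrapprox R$ points of $S$.
\end{prop}

\begin{proof}
All curves in blocks will have degree at most $e$, and Proposition \ref{localProp} will always be used with $\gamma/3$ in place of $\gamma$. A \emph{$w$-system} consists of a nonempty set $S'\subset S$ and a separated family of blocks in $S'$, each with at least $w$ points, such that
\[
w\sum\#K\gtrapprox R\,\#S'.
\]
An \emph{incidence} is a pair consisting of a block and one of its points. Put $\beta=\gamma/20$.

To obtain a first system, apply Proposition \ref{localProp} to the given graph. A block covers $\lessapprox(\#K)^2$ edges. By \eqref{fewIncidences}, the blocks with $\#K<2H^\beta$ cover a negligible proportion of the edges. So the other blocks satisfy $\sum(\#K)^2\gtrapprox R\,\#S$, and dyadic pigeonholing gives a $w$-system with $w\geq H^\beta$.

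We will show that a $w$-system with $w\geq H^\beta$ yields either the desired curve or a $w'$-system with $w'\geq H^\beta w$. Since $w\leq9H^2$, the second alternative can occur only $O(1)$ times. Thus the implicit constants stay under control, and the proposition will follow.

\medskip
\noindent{\bf Step 1: Reduction modulo a new prime.}
By dyadic pigeonholing, there is a number $m$ such that the points lying in between $m/2$ and $m$ blocks carry a $\gtrsim1/\log H$ proportion of the incidences. Replace $S'$ by the set of these points, and put $n=\#S'$. Discard the blocks that retain less than a $(\log H)^{-2}$ proportion of their points. Now each block has at least $w_0=w/(\log H)^2$ points, each point lies in at most $m$ blocks, and
\[
\sum\#K\gtrsim mn,\qquad mw\gtrapprox R.
\]

Let $u=\lceil\Lambda^2\rceil$ and $J=w_0/(8eu)$, so that $m\gtrapprox R/J$. Let $p\in[J,2J]$ be prime. A primitive integer polynomial of degree at most $e$ has at most $ep$ zeros modulo $p$, so each block meets at most $2eJ$ residue classes. Within each block and each class, form as many disjoint \emph{groups} of $u$ points as possible. At most $2eJu\leq\#K/4$ points of a block are left over. Call an incidence \emph{active} for $p$ if its point has been placed in a group of its block.

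Call a class modulo $p$ \emph{heavy} if it contains more than $H^\gamma n/J^2$ points of $S'$, and \emph{light} otherwise. There are two cases.

\medskip
\noindent{\bf Step 2: The heavy case.}
Suppose that for every prime $p\in[J,2J]$, at least half of the incidences are active and lie in heavy classes. Since heavy classes exist, $J\geq H^{\gamma/2}$. By double counting, there are $\gtrapprox n$ points $P\in S'$ with the following property: for $\gtrapprox J$ primes $p$, the class of $P$ is heavy and $P$ has $\gtrapprox m$ active incidences.

Each of these incidences supplies another point in the class of $P$ modulo $p$. The blocks through $P$ have distinct moduli, so any one point is supplied $\lessapprox1$ times. Hence, if $\nu$ is the uniform measure on $S'$, then
\[
\rho_p(P)\gtrapprox\rho,\qquad\text{where}\quad\rho=\max\Big(\frac{H^\gamma}{J^2},\ \frac R{Jn}\Big).
\]
Each of these classes contains at least two points. A point other than $P$ lies in $O(1)$ of them, because the primes exceed $H^{\gamma/2}$. So the union of any half of these classes has measure $\gtrapprox J\rho$. In particular $J\rho\lessapprox1$.

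Let $D=\lceil\Lambda^A/(J\rho)\rceil$, where $A$ is a large constant. Then $D\lessapprox\min(H^{-\gamma}J,\ n/R)$. If at least half of the primes for $P$ satisfy $\rho_p(P)\geq D^{-2}$, then Definition \ref{pinnedDefn}(a) holds. If not, then Definition \ref{pinnedDefn}(b) holds.

By Lemma \ref{pinnedLem}, $\gtrapprox n$ points of $S'$ are zeros of a nonzero polynomial of degree $\lessapprox n/R$. By \eqref{exceptionalCount}, the number of $e$-exceptional points is $\lessapprox(n/R)^2H^{2/e}\leq H^{-\gamma}n$. So some component of degree at most $e$ contains $\gtrapprox R$ points, as required.

\medskip
\noindent{\bf Step 3: The light case.}
Otherwise there is a prime $p$ for which at least a quarter of the incidences are active and lie in light classes. Define a new graph by joining any two points of a group that lies in a light class. Label each edge by the modulus of the block it came from. Each label occurs fewer than $u$ times at each vertex, so this is a congruence graph. It has $\sim umn\gtrapprox Rn/J$ edges, and it is a disjoint union of graphs on the light classes $S_c\subset S'$. These classes satisfy
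\[
\sum_c(\#S_c)^{3/2}\leq n\Big(\frac{H^\gamma n}{J^2}\Big)^{1/2}\leq H^{-\gamma/2}\,\frac{Rn}J.
\]
Thus at least half of the edges lie in classes that span at least $H^{\gamma/3}(\#S_c)^{3/2}$ edges.

Apply Proposition \ref{localProp} to each such class. We obtain a separated family of \emph{auxiliary} blocks. It covers a $\gtrsim(\log H)^{-15}$ proportion of the new edges, and it has $\lessapprox H^{-\gamma/12}mn$ incidences.

Each active incidence $(P,(K,a,C))$ in a light class gave rise to $u-1$ new edges at $P$. For $\gtrapprox mn$ incidences, at least $(\log H)^{-16}u$ of these edges are covered. The covering blocks contain $P$ and have moduli dividing $a$, so there are at most $\Lambda$ of them. One of them therefore contains more than $e^2$ points of $C$. By B\'ezout's theorem, its curve is $C$. Assign its modulus $a'\mid a$ to the incidence.

For each old block, choose the modulus $a'$ that is assigned most often, and let $K^*\subset K$ be the set of points to which it is assigned. Then $\sum\#K^*\gtrapprox mn$, while $\sum\#K\leq mn$. After discarding some blocks we may assume that every $K^*$ has $\gtrapprox w$ points, and that $\sum\#K^*\gtrapprox mn$ still holds.

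Now merge the sets $K^*$ that share the same curve $C$, the same modulus $a'$, and the same class modulo $a'$. This gives new blocks $(\tilde K,a',C)$. Each point of such a block lies in an auxiliary block with modulus $a'$ and curve $C$. Since the auxiliary family is separated, so is the new family, and
\begin{equation}\label{mergedIncidences}
\sum\#\tilde K\lessapprox H^{-\gamma/12}mn.
\end{equation}

For $P\in\tilde K$, let $\mu(P,\tilde K)$ be the number of sets $K^*$ that contain $P$ and were merged into $\tilde K$. These sets come from blocks with distinct moduli, so any other point lies in $\lessapprox1$ of them. Hence $\#\tilde K\gtrapprox\mu(P,\tilde K)\,w$. The numbers $\mu(P,\tilde K)$ sum to $\gtrapprox mn$. By \eqref{mergedIncidences}, those smaller than $H^{\gamma/15}$ make a negligible contribution. Therefore
\[
\sum_{\#\tilde K\geq2H^\beta w}(\#\tilde K)^2\ \gtrapprox\sum_{\mu(P,\tilde K)\geq H^{\gamma/15}}\mu(P,\tilde K)\,w\ \gtrapprox\ mnw\ \gtrapprox\ Rn.
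\]
Dyadic pigeonholing on $\#\tilde K$ now gives a $w'$-system with $w'\geq H^\beta w$.
\end{proof}

\subsection{Proof of Theorem \ref{congThm}}

\begin{proof}[Proof of Theorem \ref{congThm}]
Let $\gamma=\eps/2$ and $e=\lceil120/\gamma\rceil$. We may assume that $\#\edges>H^\eps(\#S)^{3/2}$. Put $R=\#\edges/(2\,\#S)$, so that $R\geq H^\gamma(\#S)^{1/2}$.

As long as at least half of the edges remain, use Proposition \ref{largeCurveProp} to find a curve of degree at most $e$ containing $\gtrapprox R$ of the remaining vertices, and delete those vertices. The process ends with distinct curves $C_1,\ldots,C_m$, where
\[
m\lessapprox\#S/R\leq H^{-\gamma}(\#S)^{1/2}.
\]
At least half of the edges have an endpoint on one of these curves.

By Lemma \ref{foreignLem}, the number of edges that have exactly one endpoint on some $C_i$ is $\lessapprox m\,\#S\lessapprox H^{-2\gamma}\#\edges$. So at least a quarter of the edges have both endpoints on a common curve $C_i$. By B\'ezout's theorem,
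\[
\sum_i\#(S\cap C_i)\leq\#S+e^2m^2\leq2\,\#S.
\]
Each point of $S\cap C_i$ has at most $\kappa$ neighbors on $C_i$. Hence $\#\edges/4\leq2\kappa\,\#S$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCKKW} A.~Bakshi, A.~Conway, H.~Koml\'os, W.~Kuszmaul and A.~Westover. Lower bounds for linear hashing via arithmetic Kakeya. arXiv:2608.24866.
\bibitem{BDWY} B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff. Fractional Sylvester--Gallai theorems. \emph{Proc. Natl. Acad. Sci. USA} 110, 2013.
\bibitem{BLR} Y.~Bilu, V.~Lev and I.~Ruzsa. Rectification principles in additive number theory. \emph{Discrete Comput. Geom.} 19, 1998.
\bibitem{BCN} G.~Binyamini, R.~Cluckers and D.~Novikov. Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth. arXiv:2302.04209.
\bibitem{BP} E.~Bombieri and J.~Pila. The number of integral points on arcs and ovals. \emph{Duke Math. J.} 59, 1989.
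\bibitem{Bou91} J.~Bourgain. Remarks on Montgomery's conjectures on Dirichlet sums. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1469, 1991.
\bibitem{Bou99} J.~Bourgain. On the dimension of Kakeya sets and related maximal inequalities. \emph{Geom. Funct. Anal.} 9, 1999.
\bibitem{CK} K.~Chen and S.~Korsky. Improved bounds for distinct multiples in intervals. arXiv:2607.26450.
\bibitem{FG} \emph{Fine-grained complexity of finding collinear points and arithmetic progressions.} Preprint, arXiv:2612.35694.
\bibitem{GR} B.~Green and I.~Ruzsa. On the arithmetic Kakeya conjecture of Katz and Tao. \emph{Period. Math. Hungar.} 78, 2019.
\bibitem{GK10} L.~Guth and N.~Katz. Algebraic methods in discrete analogs of the Kakeya problem. \emph{Adv. Math.} 225, 2010.
\bibitem{GK15} L.~Guth and N.~Katz. On the Erd\H{o}s distinct distances problem in the plane. \emph{Ann. of Math.} 181, 2015.
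\bibitem{HB} D.~R.~Heath-Brown. The density of rational points on curves and surfaces. \emph{Ann. of Math.} 155, 2002.
\bibitem{HV} H.~Helfgott and A.~Venkatesh. How small must ill-distributed sets be? In \emph{Analytic Number Theory}, Cambridge Univ. Press, 2009.
\bibitem{KT99} N.~Katz and T.~Tao. Bounds on arithmetic projections, and applications to the Kakeya conjecture. \emph{Math. Res. Lett.} 6, 1999.
\bibitem{KT02} N.~Katz and T.~Tao. New bounds for Kakeya problems. \emph{J. Anal. Math.} 87, 2002.
\bibitem{KM} D.~Koukoulopoulos and J.~Maynard. On the Duffin--Schaeffer conjecture. \emph{Ann. of Math.} 192, 2020.
\bibitem{Mat} J.~Matou\v{s}ek. Efficient partition trees. \emph{Discrete Comput. Geom.} 8, 1992.
\bibitem{Wal} M.~Walsh. The algebraicity of ill-distributed sets. \emph{Geom. Funct. Anal.} 24, 2014.
\bibitem{WZ22} H.~Wang and J.~Zahl. Sticky Kakeya sets and the sticky Kakeya conjecture. arXiv:2210.09581.
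\bibitem{WZ25} H.~Wang and J.~Zahl. Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions. arXiv:2502.17655.
\bibitem{XW} X.~Wang. OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective. arXiv:2611.30274.
\end{thebibliography}

\end{document}
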